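\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,float}
\usepackage[bookmarks=false]{hyperref}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Fn}[1]{\texttt{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\begin{document}
\title{Graph Minors and Surface Embeddings\\ via Low-Congestion Shortcuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Low-congestion shortcuts give $\tO(D)$-round CONGEST algorithms for many optimization problems on networks of diameter $D$ that exclude a fixed minor. The first shortcut construction needed an embedding of the network. Haeupler, Izumi and Zuzic removed this requirement and left open whether a network of bounded genus can efficiently compute its own embedding.

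We show that it can, and we prove a distributed version of the Robertson--Seymour minor-testing theorem. For every fixed graph $H$, a deterministic algorithm decides in $\tO(D)$ rounds whether an arbitrary network contains $H$ as a minor. Hence \emph{every} minor-closed property can be decided in $\tO(D)$ rounds. For every fixed surface, a deterministic $\tO(D)$-round algorithm embeds the network in the surface or reports that this is impossible.

Our algorithms repeatedly shrink the graph by a constant factor, replacing many constant-size pieces by smaller minors of themselves that behave in the same way. The same method tests for a fixed minor in linear sequential time and in $O(\log^2 n)$ parallel time. It also gives $O(\log^2 n)$-bit proof labels for every minor-closed class.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

In the CONGEST model, the $n$ nodes of a network $G$ solve a problem by exchanging $O(\log n)$-bit messages with their neighbors in synchronous rounds. A global problem needs a number of rounds proportional to the diameter $D$. Many problems, such as the Minimum Spanning Tree (MST), need $\widetilde{\Omega}(\sqrt n)$ rounds on some networks of small diameter~\cite{DasSarma}.\footnote{The notations $\tO(\cdot)$ and $\widetilde{\Omega}(\cdot)$ suppress polylogarithmic factors in $n$.}

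Ghaffari and Haeupler avoided this barrier on planar networks in two steps. They computed a planar embedding in $\tO(D)$ rounds~\cite{GH16a}, and then used it to build \textbf{low-congestion shortcuts}~\cite{GH16b}. The second step extends to every fixed surface, but the first did not. Haeupler, Izumi and Zuzic~\cite{HIZ} responded by constructing shortcuts with no embedding at all. Their framework now covers all networks that exclude a fixed minor~\cite{GH21}.

As a result, a network can exploit its topological structure without finding that structure. Computing an embedding in a surface of bounded genus is stated as an open problem in~\cite{HIZ}. Behind it lies a more general question. Robertson and Seymour proved that every minor-closed property can be decided in polynomial time~\cite{RS13,RS20}. Can every such property also be decided in roughly diameter time? This paper answers both questions positively, and it uses shortcuts to do so.

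\subsection{A brief overview of shortcuts and graph minors}

Shortcuts are a tool for the following task.

\begin{definition}[Part-wise aggregation]
The network is divided into disjoint connected \textbf{parts}. Every node knows the ID of its part and holds an $O(\log n)$-bit value. Every node must learn the minimum value held in its part.
\end{definition}

A \textbf{model} of a graph $H$ in $G$ assigns disjoint nonempty connected \textbf{branch sets} of $G$ to the vertices of $H$, so that adjacent vertices receive sets joined by an edge. If a model exists, $H$ is a \textbf{minor} of $G$. Part-wise aggregation lets each branch set act as a single vertex, so it lets the network compute on its own minors.

The classical minor-testing algorithm does not fit this pattern. It locates a large grid-like region, deletes one irrelevant vertex from its center, and starts again. We use irrelevant vertices only in the analysis. They imply that a piece of the graph that is much larger than its interface with the rest can be replaced by a smaller minor of itself. In a graph that excludes a minor, a constant fraction of the vertices lie in such pieces of \emph{constant size}. These can all be replaced at once by table lookup. After $O(\log n)$ phases a constant number of vertices remain. Every intermediate graph is a minor of the network, so shortcuts provide the communication.

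\subsection{Our contribution}

Our main result needs no promise about the network.

\begin{theorem}\label{thm:minor}
For every fixed graph $H$ there is a deterministic CONGEST algorithm that decides in $\tO(D)$ rounds whether $H$ is a minor of the network, and finds a model if it is.
\end{theorem}

Every minor-closed class has finitely many minimal excluded minors~\cite{RS20}, so membership in any such class can be decided in $\tO(D)$ rounds. Examples are the graphs of genus at most $g$, the linklessly embeddable graphs, and the graphs that become planar after deleting $k$ vertices. Already $H=K_3$ requires $\Omega(D)$ rounds, because a long path and a long cycle look alike locally.

A drawing of a graph in a surface is described by an \textbf{embedding scheme}~\cite{MT}. Choose a local orientation at each vertex. The scheme lists the cyclic order of the edges at each vertex, and gives each edge a sign that tells whether the orientations at its ends agree along it.

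\begin{theorem}\label{thm:embed}
For every fixed surface $\Sigma$, orientable or not, there is a deterministic CONGEST algorithm that in $\tO(D)$ rounds either computes the embedding scheme of a drawing of the network in $\Sigma$ or correctly reports that no drawing exists. Each node learns the cyclic order and the signs of its edges.
\end{theorem}

The method also has consequences in other models.

\begin{theorem}\label{thm:other}
For every fixed graph $H$:
\begin{enumerate}
\item[(a)] One can decide whether an $n$-vertex graph has an $H$ minor deterministically in $O(n)$ time, and also in $O(\log^2 n)$ time on a CREW PRAM with $n$ processors.
\item[(b)] The $H$-minor-free networks have a proof labeling scheme with $O(\log^2 n)$-bit labels.
\end{enumerate}
\end{theorem}

The paper is organized as follows.
\begin{itemize}
\item In Section~\ref{sec:standins} we define \textbf{stand-ins}, which are minors of a piece that can safely take its place. We show that a piece has a stand-in of size linear in its interface. We give one version that preserves $H$ minors and one that allows drawings to be recovered locally.
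\item In Section~\ref{sec:construct} we give one algorithm that computes a constant-size stand-in for the whole network, for either version. Undoing its phases yields the embedding.
\end{itemize}

\textbf{Note:} The exponents of the logarithms are absolute, but the constant factors depend on $H$ or $\Sigma$. They come from a well-quasi-ordering argument, and we give no bound on them. Each algorithm contains a finite table, of which we prove only the existence. We do not address the other open problem of~\cite{HIZ}, the construction of near-optimal shortcuts in general graphs.

\subsection{Related work}

\paragraph{Distributed algorithms.} Planarity can be decided in $\tO(D)$ rounds~\cite{GH16a}. For planar $H$, the $H$-minor-free graphs have bounded treewidth, and a distributed version of Courcelle's theorem applies~\cite{JLMT}. For general $H$ there are property testers, which distinguish $H$-minor-free networks from those that are far from being so~\cite{ChangSu}. We know of no earlier exact $\tO(D)$-round algorithm for general $H$, or for embedding in any surface other than the sphere.

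Proof labels of $O(\log n)$ bits are known for planar and bounded-genus graphs~\cite{FFM,EL}, for some small $H$~\cite{BFP}, and for planar $H$~\cite{CKM}. Feuilloley et al.~\cite{FFM} asked about arbitrary excluded minors. Theorem~\ref{thm:other}(b) covers all of them, with one additional logarithmic factor.

\paragraph{Centralized algorithms.} The time for testing a fixed minor went from $O(n^3)$~\cite{RS13} to $O(n^2)$~\cite{KKR} and then to $n^{1+o(1)}$~\cite{KPS}. Embedding in a fixed surface is possible in linear time~\cite{Mohar,KMR} and in logarithmic space~\cite{EK}. We are not aware of an earlier linear-time or NC algorithm for general $H$.

\paragraph{Techniques.} The closest earlier result is due to Baste, Sau and Thilikos~\cite{BST}. They proved that a minor-free piece is equivalent, for minor containment, to one of size linear in its interface, and used this for dynamic programming on tree decompositions. We rely on their irrelevant-vertex theorem. Their small pieces need not be minors of the original, so Lemma~\ref{lem:linear} adapts their bound to our setting.

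Deciding a property by local replacements, many of them in parallel, is classical for graphs of bounded treewidth~\cite{ACPS,BH}. Combining separators with small certificates for planarity goes back to~\cite{EGIS}. The counting of neighborhoods in Lemma~\ref{lem:nbhd} is standard in kernelization (see, e.g.,~\cite{FLST}). Computing on minors through aggregation follows~\cite{Zuzic}.

\section{Preliminary: CONGEST Model and Graph Minors}

The network is a connected graph whose nodes have unique $O(\log n)$-bit IDs and initially know only their neighbors. In each round $O(\log n)$ bits may cross each edge, and local computation is free. In $O(D)$ rounds the nodes can build a BFS tree and learn $n$ and a $2$-approximation of $D$. The tree also supports global sums and minima in $O(D)$ rounds.

Networks that exclude a fixed minor have tree-restricted shortcuts, in the sense of~\cite{HIZ}, with congestion $O(D\log n)$ and block parameter $O(1)$~\cite{GH21}. The deterministic construction of~\cite{HHW} then gives the following.

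\begin{fact}[\cite{HIZ,HHW,GH21}]\label{f:pa}
For fixed $q$, a deterministic algorithm solves part-wise aggregation in $\tO(D)$ rounds on every $K_q$-minor-free network. It handles the input values only by copying them and taking minima.
\end{fact}

All graphs are finite and simple. Throughout, $\cC$ is a fixed minor-closed class and $q$ is an integer with $K_q\notin\cC$. There is an integer $d\ge1$ such that all graphs in $\cC$ are $d$-degenerate~\cite{Mader}. In particular, they have at most $d$ times as many edges as vertices.

We write $\tw$ for treewidth and $N(C)$ for the set of vertices outside $C$ with a neighbor in $C$. A \textbf{wall} is a subdivision of a square patch of the hexagonal grid, and its \textbf{bricks} are the subdivided hexagons. We use three standard results.

\begin{fact}[\cite{RS2}]\label{f:sep}
For every graph $P$ and $B\subseteq V(P)$ there are sets $A_1\cup A_2=V(P)$ with $|A_1\cap A_2|\le\tw(P)+1$ such that no edge joins $A_1\setminus A_2$ to $A_2\setminus A_1$, and each of these two differences contains at most $\frac23|B|$ vertices of $B$.
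\end{fact}

\begin{fact}[\cite{DH}]\label{f:wall}
Every $P\in\cC$ of sufficiently large treewidth contains a wall of height $\Omega(\tw(P))$.
\end{fact}

\begin{fact}[Labeled Graph Minor Theorem~\cite{RS20,RS23}]\label{f:wqo}
Let $P_1,P_2,\ldots$ be an infinite sequence of graphs whose vertex sets contain a fixed finite set $B$. Then for some $i<j$, the graph $P_i$ has a model in $P_j$ in which the branch set of each $b\in B$ contains $b$.
\end{fact}

\section{Stand-Ins}\label{sec:standins}

We first list the properties that a replacement rule must have and derive a size bound from them. We then verify the properties for minors and for surfaces.

\subsection{Definition}

A \textbf{piece} is a pair $\bP=(P,B)$ of a graph $P$ and a set $B\subseteq V(P)$ of \textbf{terminals}. The other vertices are \textbf{inner}, and we rename them freely. We use the following terms.
\begin{itemize}
\item A \textbf{context} for $\bP$ is a graph $F$ with $V(F)\cap V(P)=B$ and $F[B]=P[B]$.
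\item A piece $(P',B)$ is a \textbf{minor} of $\bP$ if $P'[B]=P[B]$ and $P'$ has a model in $P$ in which each terminal lies in its own branch set.
\item The piece $m\bP$ consists of $m$ copies of $\bP$ that share $P[B]$ and are otherwise disjoint.
\end{itemize}
We regard a graph as a piece with no terminals.

\begin{definition}\label{def:standin}
Let $\sqsubseteq$ be a reflexive and transitive relation on pieces, invariant under renaming vertices, such that $\bP'\sqsubseteq\bP$ implies that $\bP'$ is a minor of $\bP$. If $\bP'\sqsubseteq\bP$, we call $\bP'$ a \textbf{stand-in} for $\bP$. A piece is \textbf{reducible} if it has a stand-in with fewer vertices. We call $\sqsubseteq$ a \textbf{stand-in relation for $\cC$} if it has the following properties.
\begin{enumerate}
\item \textbf{Substitution.} If $(P',B)\sqsubseteq(P,B)$, then $(F\cup P',B^*)\sqsubseteq(F\cup P,B^*)$ for every context $F$ and every $B^*\subseteq V(F)$.
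\item \textbf{Finitely many types.} For each $B$, the pieces with terminal set $B$ can be divided into finitely many types so that a minor of $\bP$ of the same type as $\bP$ is a stand-in for $\bP$.
\item \textbf{Repetition.} If $P-B$ is connected, there is a $K$ such that $K\bP\sqsubseteq m\bP$ for all $m\ge K$.
\item \textbf{Large treewidth.} There is a constant $a$ such that every piece with $P\in\cC$ and $\tw(P)>a\sqrt{|B|+1}$ is reducible.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:linear}
For every stand-in relation for $\cC$ there is a constant $c$ such that every irreducible piece $(P,B)$ with $P\in\cC$ has at most $c(|B|+1)$ vertices.
\end{lemma}
\begin{proof}
First fix $B$, and suppose that there are arbitrarily large irreducible pieces with terminal set $B$. Then there is an infinite sequence of them, all with the same type and the same graph on $B$, whose sizes strictly increase. By Fact~\ref{f:wqo}, one of them is a minor of a later one. It is then a smaller stand-in for the later one, a contradiction. So irreducible pieces with at most $t$ terminals have at most some finite number $s(t)$ of vertices.

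Let $\alpha=2a+1$, $t_0=(40\alpha)^2$ and $\phi(t)=t-10\alpha\sqrt t$. Note that $\phi(t)\ge1$ for $t\ge t_0/4$. We show by induction that an irreducible piece with $P\in\cC$ and $t\ge t_0/4$ terminals has at most $s(t_0)\phi(t)$ vertices. This gives the lemma with $c=s(t_0)$. The claim is clear for $t\le t_0$.

Let $t>t_0$. By property~4 we have $\tw(P)+1\le\alpha\sqrt t$. Take $A_1,A_2$ from Fact~\ref{f:sep}, and put $B_j=(B\cap A_j)\cup(A_1\cap A_2)$ and $t_j=|B_j|$. The graph $P-(A_j\setminus B_j)$ is a context for $(P[A_j],B_j)$ and contains $B$. By substitution, $(P[A_j],B_j)$ is therefore irreducible. Moreover,
\[
t\le t_1+t_2\le t+2\alpha\sqrt t \qquad\text{and}\qquad t_j\le\tfrac23t+\alpha\sqrt t\le\tfrac34t .
\]
Hence $t_1,t_2\ge t/4$. This gives $(\sqrt{t_1}+\sqrt{t_2})^2\ge\frac32t$, so $\sqrt{t_1}+\sqrt{t_2}\ge1.2\sqrt t$. It follows that
\[
\phi(t_1)+\phi(t_2)\le t+2\alpha\sqrt t-12\alpha\sqrt t=\phi(t).
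\]
Applying the induction hypothesis to both sides finishes the proof.
\end{proof}

\subsection{Stand-ins for excluded minors}

Fix a graph $H$. Write $\bP'\sqsubseteq_H\bP$ if $\bP'$ is a minor of $\bP$ and, for every context $F$, the graph $F\cup P'$ has an $H$ minor exactly when $F\cup P$ does. We need the following deep result.

\begin{fact}[Baste, Sau and Thilikos~\cite{BST}]\label{f:irrelevant}
For every $H$ and $q$ there is a constant $a$ with the following property. If $(P,B)$ is a piece, $P$ is $K_q$-minor-free and $\tw(P)>a\sqrt{|B|+1}$, then there is an inner vertex $v$ with $(P-v,B)\sqsubseteq_H(P,B)$.
\end{fact}

This statement combines two steps of~\cite{BST}. First, the treewidth is $O(\sqrt{|B|+1})$ if $B$ meets the compass of every homogeneous flat wall of a suitable constant height. Second, if $B$ misses such a compass, then a vertex of the wall can be deleted whatever the context. The second step is a form of the irrelevant-vertex theorem of~\cite{RS13}.

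\begin{lemma}\label{lem:minorrel}
For every $q$, the relation $\sqsubseteq_H$ is a stand-in relation for the $K_q$-minor-free graphs.
\end{lemma}
\begin{proof}
Reflexivity and transitivity are clear. Substitution holds because, if $F^*$ is a context for $(F\cup P,B^*)$, then $F^*\cup F$ is a context for $(P,B)$.

Let the type of $\bP$ consist of $P[B]$ and the set of contexts $F$ for which $F\cup P$ has an $H$ minor. Having an $H$ minor is expressible in monadic second-order logic. By Courcelle's recognizability theorem~\cite{Courcelle}, only finitely many such sets of contexts occur for each $B$. This gives property~2. The set of contexts for $m\bP$ can only grow with $m$, so it is eventually constant. This gives property~3. Property~4 is Fact~\ref{f:irrelevant}.
\end{proof}

\subsection{Stand-ins for surfaces}

The relation $\sqsubseteq_H$ suffices to decide whether a graph embeds in a surface. To construct an embedding we need more: a drawing of a stand-in must leave room for the original piece, without moving the rest of the graph.

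Fix a closed connected surface $\Sigma$ of Euler genus $g$, and let $\cC$ be the class of graphs that can be drawn in it. All drawings are piecewise linear and free of crossings. We use two standard facts about surfaces. A connected compact surface of Euler genus $g'$ with $f$ boundary circles has Euler characteristic $\chi=2-g'-f$. Disjoint subsurfaces of $\Sigma$ have total Euler genus at most $g$.

A \textbf{template} over $B$ is a compact surface, possibly disconnected, in which every component has a boundary. Finitely many boundary points are marked as \textbf{ports}, and each port is labeled by an element of $B$. A piece $(P,B)$ \textbf{fits} in a template if its inner vertices and their incident edges can be drawn in the interior of the template, except that each edge to a terminal $b$ ends at some port labeled $b$. Several edges may end at the same port.

A \textbf{drawing of a piece} is a drawing in $\Sigma$ of $P$ without the edges between terminals. Thicken such a drawing slightly, letting the band around an edge taper to a point where it reaches a terminal. Regarding these tips as distinct ports gives a template, the \textbf{sleeve} of the drawing. It has one component for each component of $P-B$.

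\begin{definition}
We write $\bP'\sqsubseteq_\Sigma\bP$ if $\bP'$ is a minor of $\bP$ and $\bP$ fits in the sleeve of every drawing of $\bP'$.
\end{definition}

Call a component of a template a \textbf{small disc} if it is a disc with at most two ports. We \textbf{simplify} a sleeve by applying the following moves for as long as possible. Each move decreases the total number of boundary circles and ports.
\begin{enumerate}
\item[(S1)] If a component has two boundary circles, one of them without ports, cut it along an arc that joins these circles and avoids all ports.
\item[(S2)] If two distinct ports with the same label are consecutive on a boundary circle, unmark one.
\item[(S3)] If two small discs have the same multiset of labels, discard one.
\end{enumerate}

\begin{lemma}\label{lem:templates}
The moves do not change which pieces fit. If $|B|=t$, then a simplified sleeve has at most $3g+4t$ components that are not small discs. Up to homeomorphisms that preserve labeled ports, there are finitely many simplified sleeves over $B$.
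\end{lemma}
\begin{proof}
Each move produces a template contained in the old one, so no new piece fits. We check the converse for each move. The result of (S1) is homeomorphic, with its ports, to the old template with the port-free circle capped by a disc, and this contains the old template. In (S2), the edges that end at the unmarked port can be extended along the boundary to the other port. In (S3), two copies of the disc can be placed side by side inside one.

The simplified sleeve still lies in $\Sigma$, touching the terminals exactly at its ports; after (S2) we retract the unmarked tip slightly. By (S1), a component without ports has one boundary circle. It is therefore a disc or has positive Euler genus. The components of the second kind number at most $g$, and each has Euler genus at most $g$.

Now consider the components $A$ that have ports. Let $p(A)$ be the number of ports of $A$, and let $p=\sum_Ap(A)$. Let $R\subseteq\Sigma$ be the union of these components and a small closed neighborhood of each terminal that has a port. Let $f$ be the number of boundary circles of $R$. Then
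\[
\chi(R)\le t+\sum_A\chi(A)-p \qquad\text{and}\qquad \chi(R)+f\ge-g .
\]
Around the terminals there are $p$ gaps between cyclically consecutive ports. By (S1), every boundary circle of $R$ passes through a gap. If a circle passes through only one gap, then the ports on the two sides of the gap have the same label and are consecutive on the boundary of the template. By (S2) they are the same port, which is then the only port at its terminal. So at most $t$ circles pass through only one gap, and $f\le(p+t)/2$. Combining the three inequalities gives
\[
\sum_A\Big(\frac{p(A)}2-\chi(A)\Big)\le g+\frac{3t}2 .
\]
A disc with one port contributes $-\frac12$, and by (S3) there are at most $t$ of these. A disc with two ports contributes $0$. Every other component contributes at least $\frac12$, and together they contribute at most $g+2t$. Hence there are at most $2g+4t$ of them, and their Euler characteristics and port counts are bounded. By (S3) the number of small discs is bounded as well. The last claim now follows from the classification of compact surfaces.
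\end{proof}

It is well known that a vertex surrounded by many planar cycles does not affect embeddability (see, e.g.,~\cite{MT,KMR}). We need this with the redrawing confined to the sleeve, so we include a proof.

\begin{lemma}\label{lem:surfacewall}
There is a constant $a$ such that every piece with $P\in\cC$ and $\tw(P)>a\sqrt{|B|+1}$ has an inner vertex $v$ with $(P-v,B)\sqsubseteq_\Sigma(P,B)$.
\end{lemma}
\begin{proof}
Fix a drawing of the graph $P$ in $\Sigma$. By Fact~\ref{f:wall}, $P$ contains a wall $W$ of height $\Omega(a\sqrt{|B|+1})$.

\textbf{Finding a disc without terminals.} Call a brick \emph{bad} if it does not bound a disc whose interior avoids $W$. Consider $m\ge1$ bad bricks that are at least five rows or columns away from each other and from the perimeter. The rest of $W$ is connected and has an edge to each of them. So if we cut $\Sigma$ along these bricks, the rest of $W$ lies in a single component, and this component has at least $m$ boundary circles. Its Euler characteristic is at most $2-m$. No other component is a disc, since the bricks are bad, so each has $\chi\le0$. Thus $2-g\le2-m$, that is, $m\le g$. It follows that only $O(g)$ bricks away from the perimeter are bad.

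If a subwall has no bad brick, the discs of its bricks form one closed disc, and disjoint subwalls give disjoint discs. For large $a$ we can find $|B|+1$ disjoint such subwalls of any required constant height. One of their discs contains no terminal. Inside it, $W$ has disjoint cycles $Z_1,\ldots,Z_{2g+2}$ that bound nested discs $U_1\supset\cdots\supset U_{2g+2}$, and a vertex $v$ in the interior of $U_{2g+2}$.

\textbf{Forming rings.} For each even $j$, enlarge $U_j$ to a maximal disc that is bounded by a cycle of $P$ and lies in the interior of $U_{j-1}$. We keep the names $U_j$ and $Z_j$. Let $Q_j$ be the subgraph drawn in $U_{j-1}$, and let $O_j$ be the component of $Q_j-V(Z_j)$ that contains $Z_{j-1}$. Let $R_j$ consist of $O_j$, $Z_j$ and the edges between them. It is connected, since a path from $v$ to $Z_{j-1}$ meets $Z_j$. The $g+1$ graphs $R_j$ are disjoint and avoid $v$ and $B$.

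Let $J_j=Q_j-V(O_j)$. This graph contains $v$, and every edge that leaves it joins $Z_j$ to $O_j$. We claim that $J_j$ can be drawn in a disc with boundary $Z_j$. Indeed, no path of $J_j$ outside $U_j$ joins two distinct vertices of $Z_j$, because such a path would enlarge $U_j$. So the parts of $J_j$ outside $U_j$ are planar and are attached at no more than one vertex each. They can be moved inside.

\textbf{Redrawing.} Take any drawing of the piece $(P-v,B)$. One of the $g+1$ graphs $R_j$ has a neighborhood of Euler genus $0$ in this drawing. Since $O_j$ is connected, the Jordan curve theorem shows that all edges from $Z_j$ to $O_j$ leave $Z_j$ on the same side. Erase all of $J_j$ except a path $Z_j-e$, where $e$ is any edge of $Z_j$. Along the other side of this path, the sleeve contains a thin disc that meets the remaining drawing only in the path. Draw $J_j$ in this disc, with $e$ along the rest of its boundary. This fits $(P,B)$ in the sleeve.
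\end{proof}

\begin{lemma}\label{lem:surfacerel}
The relation $\sqsubseteq_\Sigma$ is a stand-in relation for the graphs that can be drawn in $\Sigma$.
\end{lemma}
\begin{proof}
A piece fits in the sleeve of any of its own drawings, so the relation is reflexive. Fitting $\bP'$ in a sleeve gives a drawing of $\bP'$ whose own sleeve can be taken inside the first one, so the relation is transitive.

For substitution, take a drawing of $(F\cup P',B^*)$. It contains a drawing of $(P',B)$. A thin enough sleeve of the latter lies inside the sleeve of the former and meets $F$ only in $B$. We fit $(P,B)$ there.

Let the type of $\bP$ be the set of homeomorphism classes of simplified sleeves that arise from its drawings. By Lemma~\ref{lem:templates} there are finitely many types. Suppose that $\bP'$ has the same type as $\bP$. Then every sleeve of $\bP'$ simplifies to a template that also arises from $\bP$. So $\bP$ fits in this template, and hence in the sleeve. This gives property~2.

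For repetition, let $K>3g+4|B|$ and take a drawing of $K\bP$. Moves (S1) and (S2) act on each copy separately, and (S3) discards only small discs. By Lemma~\ref{lem:templates}, the sleeve of some copy therefore simplifies to a small disc. The piece $\bP$ fits in this disc, and any number of copies fit in it side by side. Finally, property~4 is Lemma~\ref{lem:surfacewall}.
\end{proof}

\subsection{Main result and applications}

Section~\ref{sec:construct} proves the following general statement.

\begin{theorem}\label{thm:general}
Fix a stand-in relation for $\cC$. There is a deterministic $\tO(D)$-round CONGEST algorithm that, on any network $G$, either correctly reports that $G\notin\cC$, or computes a stand-in $G^*\sqsubseteq G$ with $O(1)$ vertices together with a model of $G^*$ in $G$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Let $q=|V(H)|+2$, and apply Theorem~\ref{thm:general} to $\sqsubseteq_H$ and the $K_q$-minor-free graphs. If the algorithm reports that $G\notin\cC$, then $G$ has a $K_q$ minor and hence an $H$ minor. Otherwise all nodes learn $G^*$, which has an $H$ minor exactly when $G$ does. In this case a model of $H$ in $G^*$ immediately gives one in $G$.

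It remains to find a model in the first case. Name each edge by the IDs of its ends. Let $G[\le x]$ consist of the BFS tree and all other edges with names at most $x$. This network has diameter at most $2D$. With $O(\log n)$ runs of the decision algorithm, binary search finds the first of these networks that has an $H$ minor. It is either a tree or an $H$-minor-free graph plus one edge, so it is $K_q$-minor-free. Running the algorithm on it produces a model.
\end{proof}

\section{Constructing Stand-Ins}\label{sec:construct}

Fix a stand-in relation for $\cC$. We first describe the algorithm independently of the model of computation, and then implement it.

\subsection{Overview of the algorithmic framework}

The algorithm \Fn{Compress} uses two subroutines. \Fn{Split} breaks a graph into components of constant size by removing a small set $X$ of vertices. \Fn{Shrink} then replaces or deletes most of these components. \Fn{Split} is the clustering method of Czygrinow, Ha\'n\'ckowiak and Wawrzyniak~\cite{CHW}, applied to the vertices of low degree.

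\paragraph{Subroutine \Fn{Split}.} Given a constant $\varepsilon>0$, let $\Delta=\lceil4d/\varepsilon\rceil$, and let $k$ be a constant with $d(1-\frac1{6d})^k\le\varepsilon/4$. Put the vertices of degree greater than $\Delta$ into $X$, and make each other vertex a cluster. The \emph{weight} between two clusters is the number of edges that join them. Repeat the following $k$ times.
\begin{enumerate}
\item Each cluster that has a neighboring cluster points to one of maximum weight.
\item Properly $3$-color the graph of pointers, which has out-degree at most one.
\item Choose the ordered pair of colors whose pointers have the largest total weight, and merge the tail of each such pointer into its head.
\end{enumerate}
Finally, add to $X$ both ends of every edge between different clusters.

\begin{lemma}\label{lem:split}
There is a constant $r=r(\varepsilon)$ such that, for every graph $G$, each component of $G-X$ has at most $r$ vertices, all of degree at most $\Delta$ in $G$. If $G\in\cC$, then $|X|\le\varepsilon|V(G)|$.
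\end{lemma}
\begin{proof}
The chosen pointers form stars, so an iteration raises the maximum cluster diameter from $\rho$ to at most $3\rho+2$. The clusters thus have bounded diameter and bounded degree, which gives $r$.

Let $G\in\cC$ have $n$ vertices. At most $2dn/\Delta\le\varepsilon n/2$ of them have degree greater than $\Delta$. The graph of clusters is a minor of $G$, so it can be oriented with out-degree at most $d$. The pointers therefore have total weight at least a $1/d$ fraction of the weight between clusters. Each iteration removes at least a $1/(6d)$ fraction of that weight, which starts at no more than $dn$. At most $\varepsilon n/4$ edges remain between clusters at the end.
\end{proof}

The components of $G-X$ attach to $X$ in few different ways.

\begin{lemma}\label{lem:nbhd}
Let $G\in\cC$ and $X\subseteq V(G)$. Let $\mathcal N$ be a family of distinct nonempty sets, each of the form $N(C)$ for a component $C$ of $G-X$, and let $Y=\bigcup\mathcal N$. Then $\sum_{N\in\mathcal N}|N|\le c_1|Y|$, where $c_1=d(1+d+2^d)$.
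\end{lemma}
\begin{proof}
Choose one component for each set and contract it to a vertex. These vertices and $Y$ span a bipartite minor of $G$, so $\sum|N|\le d(|Y|+|\mathcal N|)$.

Now process the contracted vertices one at a time. If a vertex has two neighbors in $Y$ that are not yet adjacent, contract it into one of them. The resulting graph on $Y$ lies in $\cC$, and each contraction adds an edge to it, so there are at most $d|Y|$ contractions. Every other set in $\mathcal N$ is a clique of this graph. A $d$-degenerate graph on $Y$ has at most $2^d|Y|$ nonempty cliques. Hence $|\mathcal N|\le(d+2^d)|Y|$.
\end{proof}

A component $C$ of $G-X$ defines the piece $\bP_C=(G[C\cup N(C)],N(C))$. Two components are \textbf{twins} if they have the same neighborhood and their pieces are isomorphic by a map that fixes each terminal. A component is \textbf{narrow} if $|N(C)|<q$, the graph of $\bP_C$ lies in $\cC$, and $\bP_C$ is irreducible.

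\paragraph{Choice of constants.} By Lemma~\ref{lem:linear}, the piece of a narrow component has at most $cq$ vertices. So there is a constant $\tau$ such that the narrow components with any one neighborhood form at most $\tau$ classes of twins. Likewise, one constant $K$ satisfies the repetition property for all their pieces. For $\sqsubseteq_\Sigma$ we take $K>3g+4q$. None of these constants depends on $\varepsilon$. We may therefore set
\[
M=\max\{q,K\tau\},\qquad c_2=2Mcc_1+1,\qquad \varepsilon=\frac1{4c_2},
\]
which determines $\Delta$ and $r$. Finally, we fix a \textbf{table} that lists, for each reducible piece with at most $r(\Delta+1)$ vertices, a smaller stand-in and its model.

\begin{algorithm}[H]
\caption{\Fn{Shrink}}
\begin{enumerate}
\item Compute $X$ with \Fn{Split}.
\item For each component $C$ of $G-X$ whose piece is reducible, replace $\bP_C$ by its stand-in from the table.
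\item In each class of narrow twins with more than $K$ members, keep $K$ members and delete the others.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:shrink}
For every graph $G$, the output $G'$ of \Fn{Shrink} satisfies $G'\sqsubseteq G$. If $G\in\cC$ has $n\ge4c_2$ vertices, then $G'$ has at most $(1-\frac1{2r})n$ vertices.
\end{lemma}
\begin{proof}
Each change replaces a piece with terminals in $X$ by a stand-in; for step~3 this is the repetition property. The pieces have disjoint sets of inner vertices, and $G[X]$ never changes. We can thus perform the changes one at a time, and $G'\sqsubseteq G$ follows from substitution and transitivity.

Let $G\in\cC$, and consider the unchanged components with a given neighborhood $N$. They are irreducible, so each has at most $c(|N|+1)$ vertices by Lemma~\ref{lem:linear}. If $|N|<q$, they are narrow, and there are at most $K\tau$ of them. If $|N|\ge q$, there are fewer than $q$ of them, since otherwise $G$ has a $K_{q,q}$ minor and hence a $K_q$ minor. By Lemmas~\ref{lem:nbhd} and~\ref{lem:split}, the set $X$ and the unchanged components together contain at most
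\[
|X|+Mc\sum_N(|N|+1)\ \le\ |X|+Mc(2c_1|X|+1)\ \le\ c_2(|X|+1)\ \le\ n/2
\]
vertices. So at least $n/(2r)$ components change, and each of them loses a vertex.
\end{proof}

\paragraph{Algorithm \Fn{Compress}.} Let $G_0=G$. While $G_i$ has at least $4c_2$ vertices, run a \textbf{phase} that computes $G_{i+1}$ from $G_i$ by \Fn{Shrink}. If the number of vertices does not fall by the factor in Lemma~\ref{lem:shrink}, \textbf{abort}. Otherwise return the last graph as $G^*$.

There are $O(\log n)$ phases, and $G^*\sqsubseteq G$. Each $G_i$ is a minor of $G$, so an abort proves that $G\notin\cC$.

\subsection{Warm-up: sequential and parallel versions}

\begin{proof}[Proof of Theorem~\ref{thm:other}(a)]
Run \Fn{Compress} for $\sqsubseteq_H$ and decide as in the proof of Theorem~\ref{thm:minor}. Let $G_i$ have $n_i$ vertices, renumbered $1,\ldots,n_i$. If it has more than $dn_i$ edges, we may abort at once.

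Clusters have constant size and degree, and a graph of out-degree one can be $3$-colored in linear time. So \Fn{Split} takes $O(n_i)$ time. To find $\bP_C$, each component makes $O(1)$ adjacency queries about $N(C)$. We answer all the queries by radix sorting them together with the edge list. A table lookup takes constant time. A second radix sort, by neighborhood and isomorphism class, groups the narrow twins. A phase therefore takes $O(n_i)$ time, and $\sum_in_i=O(n)$.

On a PRAM with $n$ processors, a phase consists of $O(1)$ sorts, prefix sums and $3$-colorings, along with constant work per vertex. Each takes $O(\log n)$ time~\cite{Cole,GPS}.
\end{proof}

\subsection{The $\tO(D)$-round distributed version}

Fact~\ref{f:pa} assumes that the network excludes a minor, which is what we want to test. We first make its failure detectable.

\begin{lemma}\label{lem:checked}
On any network $G$, a deterministic algorithm can in $\tO(D)$ rounds either solve part-wise aggregation or correctly report that $G\notin\cC$.
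\end{lemma}
\begin{proof}
Append to each value the ID of its part. Run the algorithm of Fact~\ref{f:pa} for the number of rounds guaranteed on $K_q$-minor-free networks. A node objects if it cannot follow the protocol, has no output, or has an output that carries another part's ID or exceeds its own input. It also objects if a neighbor in its part has a different output. Objections are collected on the BFS tree, and there are none if $G\in\cC$.

If nobody objects, then each part agrees on a value that is at most all of its inputs. Values are only copied and compared, so this value is one of the part's inputs. It is therefore the minimum.
\end{proof}

\paragraph{Representing $G_i$.} Each vertex of $G_i$ has a connected branch set in $G$ and bears the ID of one of its nodes. It has a \textbf{state} of polylogarithmic length, known to all nodes of the branch set. Each network edge is \textbf{live} or \textbf{dead}. Two vertices of $G_i$ are adjacent exactly when a live edge joins their branch sets. Dead edges and deleted nodes remain available for communication. A live edge may also store a \textbf{record} of polylogarithmic length.

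In an \textbf{exchange}, each live edge offers each of its two vertices at most one item of polylogarithmic length, computed from its record and the two states. Each vertex then learns the $O(1)$ smallest distinct items offered to it. An exchange reduces to polylogarithmically many aggregations with the branch sets as parts: we find the items one at a time, $O(\log n)$ bits at a time. By Lemma~\ref{lem:checked}, it takes $\tO(D)$ rounds or lets us abort.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We implement a phase with $O(\log n)$ exchanges and $O(\log n)$ operations on the BFS tree.

\textbf{Splitting.} One exchange tells each vertex whether its degree exceeds $\Delta$. A vertex of degree at most $\Delta$ can learn the states of all its neighbors in one exchange. Clusters consist of $O(1)$ such vertices, so a round of communication between adjacent clusters costs $O(1)$ exchanges. The $3$-coloring takes $O(\log^*n)$ such rounds~\cite{GPS}, and global sums select the pair of colors. Afterwards each component $C$ learns its vertices, their incident edges, and $N(C)$.

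\textbf{Assigning owners.} A vertex of $X$ may have too many neighbors to hear from them all. We therefore give each edge of $G_i$, and each distinct nonempty set $N(C)$, an \textbf{owner} among its vertices. We treat the two families separately, by peeling as in~\cite{BE}. In each step, every vertex is offered the unowned sets that contain it. If there are at most $2c_1$ of them, it becomes an owner of them all and lists them in its state. A step costs $O(1)$ exchanges, and each vertex owns $O(1)$ sets. A set may acquire several owners, which then make identical decisions.

Suppose that $G_i\in\cC$, and let $Y$ be the union of the unowned sets of one family. Their total size is at most $c_1|Y|$, by Lemma~\ref{lem:nbhd} for neighborhoods and by degeneracy for edges. So at least half of the vertices of $Y$ become owners and leave $Y$ in each step. If a set is still unowned after $\lceil\log_2n\rceil+1$ steps, we abort.

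\textbf{Replacing pieces.} Each component reads the edges inside $N(C)$ from the states of its neighbors. It now knows $\bP_C$ and can consult the table. To apply a replacement, it merges and deletes branch sets as the model prescribes. A merged set takes the ID of its terminal if it has one, and otherwise the smallest ID among the merged vertices. Among the live edges incident to $C$, those that represent an edge of the stand-in with an inner end stay live. The others die.

\textbf{Deleting twins.} Name each component by its smallest vertex ID. For each set it owns and each of the at most $\tau$ classes of narrow twins on that set, an owner learns the $K$ smallest names in one exchange and writes them into its state. The other members of the class read this list and delete themselves. For $N(C)=\emptyset$, the root of the BFS tree plays the role of the owner. All decisions are made on $G_i$, and the replacements and deletions take effect together at the end of the phase.

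A global sum counts the vertices of $G_{i+1}$. After the last phase, the $O(1)$ vertices and edges of $G^*$ are announced on the BFS tree. The total is $O(\log^2n)$ exchanges and tree operations, and hence $\tO(D)$ rounds.
\end{proof}

\subsection{Recovering the embedding}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Run \Fn{Compress} for $\sqsubseteq_\Sigma$, with each node remembering all phases. If it aborts, or if the minor $G^*$ cannot be drawn in $\Sigma$, then $G$ cannot be drawn in $\Sigma$. Otherwise choose a drawing of $G^*$ and undo the phases in reverse order.

We maintain the embedding scheme of a drawing of $G_i$ in $\Sigma$. Each end of an edge has a \textbf{key}, which is a sequence of integers. At each vertex no key is a prefix of another, and the lexicographic order of the keys gives the cyclic order of the edges. The record of a live network edge holds the two keys and the sign of the edge of $G_i$ that it represents.

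Suppose that we have such records for $G_{i+1}$. The stand-ins and kept twins of this phase have sleeves that meet each other and the rest of the drawing only in $X$. We may therefore redraw inside all these sleeves independently.

\textbf{Undoing a replacement.} Let $\bP'$ be the stand-in for $\bP_C$. Its inner vertices have bounded degree, so one exchange in $G_{i+1}$ gives them the records of their edges. With $O(1)$ exchanges in $G_i$, all of $C$ learns these records. They determine the sleeve of $\bP'$ up to homeomorphism, together with the local orientations at its ports.

Since $\bP'\sqsubseteq_\Sigma\bP_C$, the piece $\bP_C$ fits in this sleeve. There are finitely many cases, and we fix one way of fitting for each. It gives the cyclic orders at the vertices of $C$, the signs of their edges, and an ordered list of new edges at each port. The vertices of $C$ give their edges fresh keys. If a port belonged to an edge with key $\kappa$ at a terminal, the new edges at that port receive the keys $(\kappa,1),(\kappa,2),\ldots$. They take the place of the old edge in the cyclic order, and no other key at the terminal changes.

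\textbf{Restoring twins.} Consider a class in which twins were deleted. By the proof of Lemma~\ref{lem:surfacerel}, the sleeve of one of the $K$ kept twins simplifies to a small disc. Each kept twin tests this from its records. The owner selects the successful twin with the smallest name and publishes its records.

From these records, the selected twin and all deleted twins compute the same small disc and the same way of fitting one copy in it. They place their copies side by side in the disc, in order of their names. Consider a port of the disc with old key $\kappa$. The $j$-th edge at this port of the copy named $x$ receives the key $(\kappa,\pm x,j)$. The sign tells whether the copies appear in increasing or decreasing order at this port, and it depends only on the published records.

A phase costs $O(1)$ exchanges and tree operations, and it lengthens each key by $O(\log n)$ bits. All records thus have $O(\log^2n)$ bits. When we reach $G_0=G$, each node sorts its edges by their keys.
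\end{proof}

\subsection{Certifying the computation}

In a \textbf{proof labeling scheme}~\cite{KKP}, a prover gives each node a label. Each node then accepts or rejects, based on its ID, its label and the labels of its neighbors. A labeling accepted by all nodes must exist exactly when the network has the property in question.

\begin{proof}[Proof of Theorem~\ref{thm:other}(b)]
The prover runs \Fn{Compress} for $\sqsubseteq_H$. For each phase $i$, it writes at each node the ID and the following $O(\log n)$-bit state of the vertex of $G_i$ that contains the node:
\begin{itemize}
\item whether the vertex lies in $X$, the edges it owns, and the neighborhoods it owns with their lists of kept twins;
\item for a vertex outside $X$, a description of its component, consisting of the piece, the lists held by its terminals, and the action taken on it.
\end{itemize}
The phase in which a network edge dies is written at one of its ends, with at most $d$ edges per node. Every label also contains the number of phases and the graph $G^*$.

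By comparing adjacent labels, the verifier checks that all nodes agree on the global data, that each branch set agrees on its state, and that $G_{i+1}$ arises from $G_i$ by the stated actions. It also checks the following.
\begin{enumerate}
\item The owned edges are exactly the edges of $G_i$.
\item Each vertex outside $X$ has exactly the neighbors shown in its description. Its inner neighbors hold the same description. Its terminal neighbors lie in $X$ and hold the lists shown. The description has connected inner vertices, a neighbor for each terminal, and the terminal edges given by those lists.
\item Each replacement is taken from the table. Each deleted component is narrow, and one of its terminals lists $K$ distinct twins of it. Every listed twin exists and is kept.
\item The last graph is a subgraph of $G^*$, and $G^*$ has no $H$ minor.
\end{enumerate}
A claim about \emph{all} live edges at a vertex is checked directly at those edges. In each phase, each vertex also makes $O(1)$ claims that \emph{some} live edge at it satisfies a condition. The prover certifies such a claim by writing, at each node of the branch set, its distance within the set to such an edge. Lists of twins with an empty neighborhood are written at all nodes and certified in the same way, with distances in the whole network.

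Each phase uses $O(\log n)$ bits per node. If $G$ is $H$-minor-free, then \Fn{Compress} does not abort and all checks pass. Conversely, if all checks pass, then by induction each phase replaces pieces by stand-ins. The last graph is then an $H$-minor-free stand-in for $G$, so $G$ is $H$-minor-free.
\end{proof}

\end{document}
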